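\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\mathrm d}
\newcommand{\D}{\mathrm D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

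\title{A mass gap at almost every external field for sine--Gordon up to $8\pi$ and for $P(\varphi)_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the massive sine-Gordon model, for all $\beta^2<8\pi$, and the $P(\varphi)_2$ model, for every polynomial bounded from below, are generically massive, however strong the interaction. If the susceptibility is finite at the external field $h$, then the periodic states converge to a state with a unique vacuum and a mass gap. These values of $h$ form an open set whose complement has Lebesgue measure zero. The proof represents correlations by the sign clusters of the difference of two copies of the field. A long cluster would produce a fluctuation that a finite susceptibility does not allow.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the mass gap of two-dimensional scalar Euclidean quantum field theories (EQFTs) when there is no small parameter. We consider measures of the formal type
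\[
\text{``}\nu_h(\dd\varphi)=\Xi^{-1}\exp\Big(-\int_{\R^2}\big(V(\varphi)-h\varphi\big)\Big)\mu(\dd\varphi)\text{''},
\]
where $\mu$ is the Gaussian free field of mass $m>0$ and $h\in\R$ is an external field. The interaction is one of the following, with $\llbracket\cdot\rrbracket$ denoting Wick ordering.
\begin{enumerate}
\item[(SG)] $V(\varphi)=-\lambda\llbracket\cos(\beta\varphi)\rrbracket$, with $0<\beta^2<8\pi$ and $\lambda>0$.
\item[(P)] $V(\varphi)=\llbracket P(\varphi)\rrbracket$, with $P$ a real polynomial bounded from below.
\end{enumerate}
In case (SG), a constant shift of $\varphi$ removes $h$ and turns the cosine into $\cos(\beta\varphi+\theta)$, where $\theta=\beta h/m^2$. The angles $0$ and $\pi$ correspond to the two signs of the coupling constant. At $\beta^2=4\pi$ one obtains the bosonised massive Schwinger model with vacuum angle $\theta$.

Gubinelli and Meyer \cite{GM} construct the sine-Gordon field for $\beta^2<6\pi$. They prove uniqueness and exponential decay of correlations for small coupling, and they expect uniqueness to fail for large coupling. In case (P), phase transitions are known to occur \cite{GJS75}. A gap at all parameters is therefore too much to ask for. We show that the exceptions are rare at every coupling, and that they can be read off from the pressure.

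We start from the lattice approximation. Let $\eps\in2^{-\mathbb N}$, and let $\T$ be a torus whose sides are powers of two, at least $16$, with ratio at most two. With $\int=\eps^2\sum_x$, set
\begin{equation}\label{eq:lattice}
\nu_{\eps,\T,h}(\dd\varphi)\propto\exp\Big(-\frac12\sum_{x\sim y}(\varphi_x-\varphi_y)^2-\int\Big(\frac{m^2}2\varphi^2+V(\varphi)-h\varphi\Big)\Big)\prod_x\dd\varphi_x .
\end{equation}
The Wick ordering refers to the free field on $\eps\Z^2$. These measures are tight as $\eps\to0$. Fix any sequence $\eps_k\to0$ along which they converge for all $\T$ and $h$, and call the limits $\nu_{\T,h}$. The pressure
\[
p(h):=\lim_{\T\uparrow\R^2}\frac1{|\T|}\log\nu_{\T,0}\big(e^{h\varphi(1)}\big)
\]
exists and is convex (Corollary~\ref{cor:limits}). We define the susceptibility as
\[
\chi(h):=\sup_{0<t\leqslant1}\frac{p(h+t)+p(h-t)-2p(h)}{t^2}\in[0,\infty].
\]

\begin{theorem}\label{thm:main}
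In both cases \textup{(SG)} and \textup{(P)}, the set $\mathcal G:=\{h:\chi(h)<\infty\}$ is open and $\R\setminus\mathcal G$ has Lebesgue measure zero. For $h\in\mathcal G$ the following holds.
\begin{enumerate}[a)]
\item As $\T\uparrow\R^2$, the measures $\nu_{\T,h}$ converge to a translation invariant and reflection positive measure $\nu_h$ on $\mathcal S'(\R^2)$.
\item There are $C,\gamma>0$, locally uniform in $h$, such that for bounded observables $F$ and $G$ depending on the field in bounded open sets $A$ and $B$,
\[
|\Cov_{\nu_h}(F,G)|\leqslant C(1+\diam A)^2\|F\|_\infty\|G\|_\infty\,e^{-\gamma\dist(A,B)}.
\]
\item The Osterwalder--Schrader Hamiltonian of $\nu_h$ has a unique ground state and no spectrum in $(0,\gamma)$.
\end{enumerate}
\end{theorem}

For the sine-Gordon model one has $0\leqslant p(h)\leqslant h^2/2m^2$, so that $0\in\mathcal G$. This gives the following.

\begin{corollary}
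For all $\beta^2<8\pi$ and all $\lambda>0$, the sine-Gordon model has a unique vacuum and a mass gap for an open set of angles $\theta$ of full measure. This set contains $\theta=0$.
\end{corollary}

Here is an outline of the argument. Let $v$ be the normalised difference of two independent copies of \eqref{eq:lattice}, extended to the edges by Brownian bridges. Given $|v|$, the sign clusters of $v$ have independent signs, and correlations are bounded by the probability of a long cluster. There are two steps.
\begin{enumerate}
\item A long cluster $\cC$ carries mass $\int_\cC|v|$ at least proportional to its length, uniformly in $\eps$. This is a statement about short distances, where we compare the field with the free field.
\item If $\chi(h)<\infty$, the tails of $v$ are no larger than those of a white noise. A piece of cluster of length $L$ in a tube of width $L/M$ has mass of order $L$, while the noise in the tube is of order $L/\sqrt M$. Such a piece has probability $e^{-cM}$. Every long path is, at some scale, mostly covered by such tubes, and they can be chosen in only $CM^2$ ways each.
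\end{enumerate}
The length $L$ cancels in the second step. This is where the dimension two is used.

\begin{remark}
The proof gives $\gamma\geqslant\exp(-C\chi(h)^3)$ when $\chi(h)\geqslant2$, with $C$ locally uniform in $h\in\R$. In particular, the gap cannot close while the susceptibility stays bounded.
\end{remark}

\begin{remark}
We do not show that $\R\setminus\mathcal G$ is discrete, and we make no statement about the phases at $h\notin\mathcal G$. We do not address the rotation invariance of $\nu_h$ or its independence of the sequence $(\eps_k)$. The ultraviolet limit on a torus is known to exist in case (P) \cite{GRS76,GJ}, and in case (SG) for $\beta^2<6\pi$ \cite{BH}.
\end{remark}

\subsection{Related work}

For $P(\varphi)_2$, a mass gap has been established by expansions at weak coupling \cite{GJS74}, at large external field \cite{Spe} and at low temperature \cite{Imb}. For $\varphi^4_2$ with $h\neq0$ it follows from the Lee--Yang theorem \cite{GRS75}. Fr\"ohlich and Simon \cite{FSi} construct states with a unique vacuum for every $P$, without a rate of clustering. For Ising and $\varphi^4$ lattice models, a finite susceptibility implies exponential decay by inequalities of Simon's type \cite{Sim}. Such inequalities are not available for a general polynomial or for the cosine. We know of no earlier gap for general $P$ outside the range of expansions.

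For the massive sine-Gordon model, exponential decay at small coupling is proved in \cite{FSe,Bar} for $\beta^2<4\pi$ and in \cite{GM} for $\beta^2<6\pi$; see also the log-Sobolev inequality in \cite{BB}. The massless model at $\beta^2=4\pi$ is solved in \cite{BW}. Coleman \cite{Col} predicted a phase transition at $\theta=\pi$ in the Schwinger model. The recent constructions beyond $6\pi$ are in finite volume: Pelai\v c \cite{Pel} and Bonnefont, Rajam\"aki and Vargas \cite{BRV} reach $8\pi$, and Meyer \cite{Mey} extends the stochastic approach to $\frac67\,8\pi$.

Section~\ref{sec:flow} follows \cite{GM} in solving the flow equation only approximately and in applying Girsanov's theorem. The gain from charge conjugation that we use there also underlies the all-order estimates of \cite{Mey,BRV}. We give a short separate proof, because we need the lattice and bounds that are uniform in the volume.

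Swapping two copies on clusters goes back to van den Berg \cite{vdB} and Sheffield \cite{She}. The metric graph extension is due to Lupu \cite{Lup}, and we rely on its scaling limit, obtained by Aru, Lupu and Sep\'ulveda \cite{ALS20,ALS23}. The proofs of exponential decay in the planar random field Ising model \cite{AHP,DX} also improve a borderline estimate through the geometry of disagreement paths, using the tortuosity bounds of \cite{AB}. Our second step is close in spirit to these works, and to the problem of detecting a path hidden in noise \cite{ACHZ}.

\subsection{Notation and assumptions}
\begin{itemize}
\item We write $\varphi(f)=\int\varphi f$ and $Q_a=[-a,a]^2$. In an integral over a square, boundary vertices are shared equally with the adjacent squares.
\item Constants may depend on $m$, on $V$ and on a bound for $|h|$. They do not depend on $\eps$ or $\T$.
\item We set $p_{\eps,\T}(h):=|\T|^{-1}\log\nu_{\eps,\T,0}(e^{h\varphi(1)})$.
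\item In case (SG), $\alpha:=\beta^2/4\pi$ and $\delta:=1-\beta^2/8\pi>0$, so that $\alpha=2-2\delta$.
\end{itemize}

\section{Set-up for two copies of the field}

\subsection{Chessboard estimates}

Tile $\T$ by congruent lattice squares, an even number in each direction, and let $\#$ be their number. Let $F\geqslant0$ be a function of the field in one closed square, invariant under the reflections in the two axes of that square. We write $F^\otimes$ for the product of its translates over all squares. Reflection positivity through lattice lines gives the chessboard estimate \cite{FILS} for $\nu=\nu_{\eps,\T,h}$:
\begin{equation}\label{eq:chess}
\nu\Big(\prod_BF_B\Big)\leqslant\prod_B\nu(F_B^\otimes)^{1/\#}.
\end{equation}
In particular, if $f$ takes the constant value $f_B$ on each square $B$, then
\begin{equation}\label{eq:field}
\log\nu(e^{\varphi(f)})\leqslant\sum_B|B|\big(p_{\eps,\T}(h+f_B)-p_{\eps,\T}(h)\big).
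\end{equation}

Let $\cZ_\T(F)$ be the integral of $F^\otimes$ against the unnormalised weight in \eqref{eq:lattice}. In either direction it is the trace of an even power of a self-adjoint transfer operator. Consequently,
\begin{equation}\label{eq:double}
|\T|^{-1}\log\cZ_\T(F)\ \text{does not increase when a side of $\T$ is doubled.}
\end{equation}
These facts also hold on tori with sides smaller than $16$.

Write $\cZ^0_\T$ for the partition function with $V=0$ and $h=0$. Diagonalising the transfer operator of an $L\times T$ torus gives
\[
2\log\cZ^0_{L\times T}-\log\cZ^0_{L\times2T}=\sum_k\log\coth(T\Omega_k/2),\qquad\Omega_k\geqslant c(m+|k|),
\]
where $k$ runs over the lattice momenta in $\frac{2\pi}L\Z$. Summing over successive doublings, we find for a square torus $\T_0$ of side $L$ and every larger $\T$ that
\begin{equation}\label{eq:casimir}
\frac{\log\cZ^0_{\T_0}}{|\T_0|}-\frac{\log\cZ^0_\T}{|\T|}\leqslant\frac{C(1+\log_+(1/L))}{L^2}.
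\end{equation}

\subsection{The cluster representation}

Let $\varphi,\varphi'$ be independent with law $\nu_{\eps,\T,h}$, and put
\[
u=(\varphi+\varphi')/\sqrt2,\qquad v=(\varphi-\varphi')/\sqrt2 .
\]
Extend $v$ to each edge by an independent Brownian bridge of duration one, and call the resulting law $\PP$. The estimates \eqref{eq:chess} and \eqref{eq:double} hold for $\PP$ as well. A \emph{cluster} is a connected component $\cC$ of $\{v\neq0\}$. For $f\geqslant0$, its \emph{mass} is
\[
\cC(f):=\eps^2\sum_{x\in\cC}|v_x|f(x).
\]
Given $u$, the law of $v$ is the metric graph free field weighted by an even function of each $v_x$. That weight depends only on $|v|$. As for the free field \cite{Lup}, the signs of the clusters are therefore independent and uniform given $(u,|v|)$.

\begin{lemma}\label{lem:swap}\
\begin{enumerate}[a)]
\item If $F$ and $G$ depend on the field in $A$ and $B$, then
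\[
|\Cov_\nu(F,G)|\leqslant2\|F\|_\infty\|G\|_\infty\,\PP(\text{a cluster meets $A$ and $B$}).
\]
\item For $f\geqslant0$ and $a>0$, we have $\PP(\exists\,\cC:\cC(f)\geqslant a)\leqslant4\,\PP(v(f)\geqslant a)$.
\item Let $L$ be the shorter side of $\T$, and let $\T'$ be obtained by doubling one side. Let $\mathcal D$ be the event that some cluster on $\T$ has diameter at least $L/4$. If $F$ depends on a square of side $L/4$, then
\[
|\nu_{\eps,\T,h}(F)-\nu_{\eps,\T',h}(F)|\leqslant5\|F\|_\infty\PP(\mathcal D).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
a) The covariance is $\frac12\E[(F(\varphi)-F(\varphi'))(G(\varphi)-G(\varphi'))]$. Suppose no cluster meets both sets. Flipping all clusters that meet $A$ changes the sign of the first factor and preserves the second, so this event contributes zero.

b) Choose such a cluster by a rule depending only on $|v|$. With conditional probability at least $1/4$, it is positive and the other clusters together contribute a non-negative amount to $v(f)$.

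c) A field on $\T'$ is a pair of fields on $\T$ that are exchanged across a seam, which we place opposite to the square. Thus $u$ is periodic and $v$ is antiperiodic. A configuration $|v|$ admits antiperiodic signs exactly on the event $\mathcal N$ that no cluster contains a loop crossing the seam an odd number of times. In that case each cluster has two sign choices, with the same weight as before. So the new law of $(u,|v|)$ is $\PP(\,\cdot\mid\mathcal N)$.

We have $\mathcal D^c\subset\mathcal N$. On $\mathcal D^c$ the clusters meeting the square do not reach the seam, so the conditional law of $F$ given $(u,|v|)$ is the same in both systems. The claim follows if $\PP(\mathcal D)\leqslant1/2$, and it is trivial otherwise.
\end{proof}

\section{Analysis of the flow equation}\label{sec:flow}

This section concerns only case (SG) with $h=0$. We show that, at short distances, the field is a free field plus a uniformly small shift. The interaction is $e^{u_0(\varphi)}$, where $u_0(\varphi)=\lambda_\eps\int\cos(\beta\varphi)$ and $0<\lambda_\eps\lesssim\eps^{-\alpha}$.

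\subsection{Truncating the flow}

Put $\ell_s:=s+\eps$. In Appendix~\ref{app} we write the free covariance as $\int_0^\infty\Gamma_s\,\dd s$. Each $\Gamma_s$ is positive semidefinite and vanishes at distances larger than $2s$. For $s\leqslant t\leqslant1$, the kernels on $\eps\Z^2$ satisfy
\begin{equation}\label{eq:kernel}
|\nabla^j\Gamma_s|\lesssim_j\ell_s^{-1-j},\qquad\int_s^t\Gamma_{s'}(0)\,\dd s'\geqslant\frac1{2\pi}\log\frac{\ell_t}{\ell_s}-C.
\end{equation}
Let $(W_s)_{s\geqslant0}$ be the Gaussian process with independent increments for which $W_s$ has covariance $\int_s^\infty\Gamma$. Its law is denoted by $\PP^0$, and $W_0$ is the free field. Let $\cP_{s,t}$ be the Gaussian convolution with covariance $\int_s^t\Gamma$.

Fix $N$ with $2\delta(N+1)\geqslant4$. Let $r$ be small and $\eps\leqslant r$, and consider any torus with sides at least $10Nr$. For $s\leqslant r$ define
\[
u^{(1)}_s:=\cP_{0,s}u_0,\qquad u^{(n)}_s:=\frac12\int_0^s\cP_{t,s}\sum_{a+b=n}\big(\D u^{(a)}_t,\Gamma_t\D u^{(b)}_t\big)\,\dd t .
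\]
With $|f|_s^2:=(f,\Gamma_sf)$, the sum $U_s:=\sum_{n\leqslant N}u_s^{(n)}$ solves
\[
\partial_sU_s=\tfrac12\operatorname{Tr}(\Gamma_s\D^2U_s)+\tfrac12|\D U_s|_s^2-H_s,\qquad H_s:=\tfrac12\sum_{a,b\leqslant N<a+b}\big(\D u_s^{(a)},\Gamma_s\D u_s^{(b)}\big).
\]
It\^o's formula, with $s$ running from $r$ down to $0$, gives
\begin{equation}\label{eq:ito}
u_0(W_0)=U_r(W_r)+\int_0^r\big(H_s-\tfrac12|\D U_s|_s^2\big)(W_s)\,\dd s+\int\D U_s(W_s)\cdot\dd W_s .
\end{equation}

By induction,
\[
u_s^{(n)}(\varphi)=\int F^{(n)}_s\big(x;\varphi(x_1),\dots,\varphi(x_n)\big)\,\dd x_1\cdots\dd x_n .
\]
Here $F_s^{(n)}(x;\cdot)$ vanishes unless $\diam x\leqslant2(n-1)s$, and it is an even function of the form
\begin{equation}\label{eq:trig}
F(y)=\sum_{\sigma\in\{\pm1\}^n}c_\sigma e^{i\beta\sigma\cdot y},\qquad y\in\R^n .
\end{equation}
No term wraps around the torus. Hence $U_r(0)=e_r|\T|$, where $e_r$ depends on $\eps$ but not on the torus.

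\subsection{Estimates on the coefficients}

For fixed points $x_1,\dots,x_n$, define
\[
[y]:=\max_{i,j}\frac{|y_i-y_j|}{|x_i-x_j|},\qquad|F|_\ell:=\sup\{|F(y)-F(0)|:\ell[y]\leqslant1\},
\]
with $0/0=0$. We call $w\in\R^n$ a \emph{bounded direction} if $\max_i|w_i|+\ell[w]\lesssim1$.

\begin{lemma}\label{lem:contract}
Let $F$ be an even function of the form \eqref{eq:trig}, and let $\diam x\leqslant2n\ell$ with $\ell=\ell_s$.
\begin{enumerate}[a)]
\item For every bounded direction $w$, we have $|F(y)-F(0)|+|\partial_wF(y)|\lesssim e^{C\ell[y]}|F|_\ell$.
\item For $s\leqslant t\leqslant r$, we have $|\cP_{s,t}F|_{\ell_t}\lesssim(\ell_s/\ell_t)^\alpha|F|_{\ell_s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be a linear combination of at most $2^n+1$ exponentials $e^{i\omega\tau}$ with bounded real frequencies. It solves a linear differential equation of bounded order with bounded constant coefficients. By compactness of this family of equations, its Cauchy data at $0$ are controlled by $\sup_{[-1,1]}|g|$. Therefore
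\begin{equation}\label{eq:exp}
|g(\tau)|+|g'(\tau)|+|g''(\tau)|\lesssim e^{C|\tau|}\sup_{[-1,1]}|g|,\qquad\tau\in\mathbb C.
\end{equation}

a) Let $K=1\vee\ell[y]$. By periodicity we may assume $|y_1|\leqslant2\pi/\beta$, so that $|y_i|\lesssim K$ for all $i$. Apply \eqref{eq:exp} first to $F(\tau y/K)-F(0)$ at $\tau=K$, and then to $F(y+\tau w)-F(0)$ at $\tau=0$.

b) Split $F=\sum_qF^q$ according to the charge $q=\sum_i\sigma_i$. The components are Fourier coefficients with respect to constant shifts of $y$. So a) bounds $|F^0(y)-F^0(0)|$, and $|F^q(y)|$ for $q\neq0$, by $Ce^{C\ell[y]}|F|_\ell$. Let $\xi$ be the Gaussian vector with covariance $G_{ij}=\int_s^t\Gamma_{s'}(x_i-x_j)\,\dd s'$. By \eqref{eq:kernel}, $\ell[\xi]$ has uniformly Gaussian tails.

The function $\cP_{s,t}F^0$ is even and invariant under constant shifts, and it satisfies $|\cP_{s,t}F^0|_\ell\lesssim|F|_\ell$. For $\ell[y]\leqslant1$ and $|\tau|\leqslant1$, Taylor's formula and \eqref{eq:exp} give
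\[
|\cP_{s,t}F^0(\tau y)-\cP_{s,t}F^0(0)|\lesssim\tau^2|F|_\ell .
\]
Take $\tau=\ell_s/\ell_t$ and recall that $\alpha<2$.

For $q\neq0$, put $w_i=\beta q(G_{i1}-G_{11})$, which is a bounded direction by \eqref{eq:kernel}. Checking each exponential separately, we find
\[
\cP_{s,t}F^q(y)=e^{-\beta^2q^2G_{11}/2}\,\E F^q(y+\xi-\xi_1+iw),
\]
where $\xi_1$ is subtracted from all coordinates. For $\ell[y]\leqslant1$ the expectation is $O(|F|_\ell)$, by \eqref{eq:exp} at $\tau=i$. The prefactor is $O((\ell_s/\ell_t)^\alpha)$ by \eqref{eq:kernel}.
\end{proof}

\begin{lemma}\label{lem:kernels}
For $i\leqslant n\leqslant N$ and $s\leqslant r$,
\[
\sup_{x_i}\int|F_s^{(n)}(x;\cdot)|_{\ell_s}\prod_{j\neq i}\dd x_j\lesssim\ell_s^{2n\delta-2}.
\]
\end{lemma}

\begin{proof}
For $n=1$, Lemma~\ref{lem:contract}\,b) gives $\eps^{-\alpha}(\eps/\ell_s)^\alpha=\ell_s^{2\delta-2}$. For the induction step, apply Lemma~\ref{lem:contract}\,a) in each group of variables. With \eqref{eq:kernel} and $\ell=\ell_t$, this gives
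\begin{equation}\label{eq:bilinear}
\Big|\sum_{i,j}\Gamma_t(x_i-x_j')\,\partial_iF(y)\,\partial_jF'(y')\Big|\lesssim\ell^{-1}e^{C\ell([y]+[y'])}|F|_\ell|F'|_\ell .
\end{equation}
The left-hand side vanishes unless $\dist(x,x')\leqslant2t$, so the integration over the relative position contributes $\ell^2$. The source term of order $n$ therefore has norm $O(\ell_t^{2n\delta-3})$. For $n\geqslant2$, Lemma~\ref{lem:contract}\,b) bounds the norm of $u_s^{(n)}$ by a constant times
\[
\int_0^s\ell_t^{2n\delta-3}\Big(\frac{\ell_t}{\ell_s}\Big)^{2-2\delta}\dd t=\ell_s^{2\delta-2}\int_0^s\ell_t^{2(n-1)\delta-1}\dd t\lesssim\ell_s^{2n\delta-2}.\qedhere
\]
\end{proof}

\subsection{The shifted field}

Let $K_s:=|\log\ell_s|^{2/3}$, so that $e^{CK_s}\lesssim\ell_s^{-\delta}$ for any fixed $C$. Define $\tilde\D U_s(\varphi)$ like $\D U_s(\varphi)$, but integrating only over those $x$ for which $\ell_s[\varphi(x)]\leqslant K_s$. By Lemmas~\ref{lem:contract} and~\ref{lem:kernels}, the drift $b_s:=\Gamma_s\tilde\D U_s$ satisfies, for all fields,
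\[
\|b_s\|_\infty+\ell_s\Lip b_s\lesssim\ell_s^{\delta-1}.
\]
Define $\QQ$ by
\[
\frac{\dd\QQ}{\dd\PP^0}=\exp\Big(\int\tilde\D U_s(W_s)\cdot\dd W_s-\frac12\int_0^r|\tilde\D U_s(W_s)|_s^2\,\dd s\Big).
\]
For fixed $\eps$ the integrand is bounded, so Girsanov's theorem applies. Under $\QQ$ we have $W_s=\tilde W_s+Z_s$, where $\tilde W$ has law $\PP^0$ and $Z_s=\int_s^rb_t\,\dd t$. In particular,
\begin{equation}\label{eq:drift}
\|Z_s\|_\infty+\ell_s\Lip Z_s\lesssim r^\delta .
\end{equation}

\begin{proposition}\label{prop:flow}
For small $r$ and $\eps\leqslant r$, the following holds with constants independent of $r$.
\begin{enumerate}[a)]
\item On every torus with sides at least $10Nr$, we have $\log\E^0e^{u_0(W_0)}\geqslant(e_r-Cr^{-2})|\T|$.
\item On a square torus with side between $10Nr$ and $r^{1-\delta/4}$,
\[
e^{u_0(W_0)}\,\PP^0\leqslant Ce^{e_r|\T|}(\QQ+\pi),
\]
where $\pi$ is a measure of total mass at most $\omega_r:=\exp(-c|\log r|^{4/3})$.
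\end{enumerate}
\end{proposition}

\begin{proof}
a) Jensen's inequality under $\QQ$ and \eqref{eq:ito} give
\[
\log\E^0e^{u_0(W_0)}\geqslant\E_\QQ\Big[U_r(W_r)+\int_0^r\Big(H_s-\tfrac12|\D U_s-\tilde\D U_s|_s^2\Big)(W_s)\,\dd s\Big].
\]
By \eqref{eq:drift}, for each fixed $x$ the variable $\ell_s[W_s(x)]$ has uniformly Gaussian tails under $\QQ$. Lemma~\ref{lem:kernels} and \eqref{eq:bilinear} then yield
\begin{gather*}
\E_\QQ|U_r(W_r)-U_r(0)|\lesssim|\T|r^{2\delta-2},\qquad\E_\QQ|H_s|\lesssim|\T|\ell_s^{2\delta(N+1)-3},\\
\E_\QQ|\D U_s-\tilde\D U_s|_s^2\lesssim|\T|\ell_s^{-3}e^{-cK_s^2}.
\end{gather*}
The last two bounds have integrals $O(|\T|)$ over $s\in[0,r]$.

b) Let $\mathcal A$ be the event that $\ell_s\Lip W_s\leqslant K_s$ for all $s\leqslant r$. On $\mathcal A$ we have $\tilde\D U_s=\D U_s$ for all $s$, and
\[
|U_r(W_r)-U_r(0)|\lesssim|\T|r^{\delta-2}\leqslant1,\qquad\int_0^r|H_s|\,\dd s\lesssim|\T|r\leqslant1 .
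\]
So \eqref{eq:ito} gives $e^{u_0(W_0)}\PP^0\leqslant Ce^{e_r|\T|}\QQ$ on $\mathcal A$. It remains to show that $\hat\nu(\mathcal A^c)\leqslant\omega_r$, where $\hat\nu$ is the probability measure proportional to $e^{u_0(W_0)}\PP^0$. Indeed, the total mass of $e^{u_0(W_0)}\PP^0$ is then at most $2Ce^{e_r|\T|}$, and the part on $\mathcal A^c$ can be absorbed in $\pi$.

We use the Gaussian domination of Fr\"ohlich and Park \cite{FP}. For a linear functional $X$ of $(W_s)_s$, put $\vartheta(x)=\Cov^0(W_0(x),X)$. By the Cameron--Martin formula,
\begin{equation}\label{eq:FP}
\hat\nu(e^X)=e^{\Var^0(X)/2}\,\frac{\E^0e^{u_0(W_0+\vartheta)}}{\E^0e^{u_0(W_0)}}\leqslant e^{\Var^0(X)/2}.
\end{equation}
The inequality holds because the expansion of $\E^0e^{u_0(W_0)}$ in charges has non-negative terms, and the shift multiplies each term by a phase.

Consider a cell in which $\ell_s\in[\ell,2\ell]$ and $x$ ranges over a square of side $\ell$. There the process $\ell\nabla W_s(x)$ has bounded variance under $\PP^0$, and its increments have variance $O(|s-s'|/\ell+|x-x'|^2/\ell^2)$. By \eqref{eq:FP} and chaining, its supremum over the cell exceeds $K$ with $\hat\nu$-probability at most $Ce^{-cK^2}$. There are $O(\ell^{-2})$ cells for each dyadic $\ell\leqslant2r$. A union bound completes the proof.
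\end{proof}

\section{Comparison with the free field}

We now treat both models. For $R\in2^{-\mathbb N}$, tile the torus by \emph{blocks}, which are translates of $Q_{4R}$. Let $E$ be an event for the field $v$ in a block, invariant under the reflections of the block. Define
\[
\zeta(E):=\PP(E\text{ occurs in every block})^{1/\#}.
\]
Let $E^\eta$ be the set of fields within uniform distance $\eta$ of $E$. For a torus $\T_0$, let $\zeta^0_{\T_0}$ denote the same quantity for the metric graph free field of mass $m$ on $\T_0$.

\begin{proposition}\label{prop:compare}
There is a constant $C_0$ with the following property. For every $\eta>0$ there are $R\leqslant1$ and a torus $\T_0$ such that, for all small $\eps$, all $\T$ and all events $E$ as above,
\[
\zeta(E)\leqslant C_0\big(\zeta^0_{\T_0}(E^\eta)+\eta\big)^{1/4}.
\]
Moreover, $p_{\eps,\T}(h)$ is bounded, locally uniformly in $h$.
\end{proposition}

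\begin{proof}
We first take $h=0$. By \eqref{eq:double}, applied to two copies,
\begin{equation}\label{eq:reduce}
\frac{\log\zeta(E)}{64R^2}\leqslant\frac{\log\cZ^{(2)}_{\T_0}(1_E)}{|\T_0|}-\frac{2\log\cZ_\T(1)}{|\T|},
\end{equation}
where $\cZ^{(2)}$ is the unnormalised integral for two copies.

\emph{Case} (P). Take $R=1$ and let $\T_0$ have side $16$. By Nelson's estimate, the interaction density on $\T_0$ is bounded in $L^2$ of the free field, uniformly in $\eps$ \cite{GRS76,GJ}. By Jensen's inequality, $\cZ_\T(1)\geqslant e^{-C|\T|}\cZ^0_\T$. Now \eqref{eq:reduce}, the Cauchy--Schwarz inequality and \eqref{eq:casimir} give $\zeta(E)\leqslant C\zeta^0_{\T_0}(E)^{1/2}$. The same estimates, with $h\varphi$ included in $P$, bound $p_{\eps,\T}(h)$.

\emph{Case} (SG). Take $r=R$ small, and let $\T_0$ be a square torus with $\#_0\asymp|\log r|$ blocks. Apply Proposition~\ref{prop:flow}\,b) to both copies on $\T_0$, and part a) on $\T$. Under $\QQ\otimes\QQ$, the field $v$ is within uniform distance $Cr^\delta\leqslant\eta$ of a free field. This remains true on the edges if we use the same bridges. The constants $e_r$ cancel in \eqref{eq:reduce}, and with \eqref{eq:casimir} we obtain
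\[
\zeta(E)\leqslant Ce^{C|\log r|/\#_0}\big(\zeta^0_{\T_0}(E^\eta)+(3\omega_r)^{1/\#_0}\big).
\]
The prefactor is bounded independently of $r$, and $\omega_r^{1/\#_0}\to0$ as $r\to0$. Symmetry and \eqref{eq:FP} give $0\leqslant p_{\eps,\T}(h)\leqslant h^2/2m^2$.

For general $h$, the Cauchy--Schwarz inequality bounds the probability of any event by $\exp\big(|\T|(p_{\eps,\T}(2h)-2p_{\eps,\T}(h))\big)$ times the square root of its probability at $h=0$. This costs a bounded factor per block.
\end{proof}

\begin{corollary}\label{cor:limits}
For fixed $\T$, the measures $\nu_{\eps,\T,h}$ are tight and have uniformly bounded exponential moments. The limit defining $p$ exists, locally uniformly in $h$. The family $(\nu_{\T,h})_\T$ is tight on $\mathcal S'(\R^2)$.
\end{corollary}

\begin{proof}
The first claim follows from \eqref{eq:FP} or from Nelson's estimate. Let $a_{\eps,\T}(h)=|\T|^{-1}\log\cZ_\T(1)$, and let $\T_1$ be the torus of side $16$. The bounds in the last proof show that $a_{\eps,\T}(h)-a_{\eps,\T_1}(0)$ is bounded uniformly in $\eps$ and $\T$. By \eqref{eq:double}, it is monotone in $\T$. Along a subsequence of $(\eps_k)$ these differences converge for all $\T$ and $h$. The limits are bounded and monotone in $\T$, so they converge as $\T\uparrow\R^2$. Since $p_{\eps,\T}(h)=a_{\eps,\T}(h)-a_{\eps,\T}(0)$, the pressure exists. Convexity makes the convergence locally uniform.

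Finally, \eqref{eq:field} on finer and finer tilings gives $\nu_{\T,h}(e^{\varphi(f)})\leqslant e^{C\|f\|_1}$ for smooth $f$ with $\|f\|_\infty\leqslant1$. This implies tightness.
\end{proof}

\section{Clusters carry mass}

On the lattice, a cluster could be long and yet have negligible mass. We exclude this as follows. For the free field, the signs of macroscopic clusters are determined by macroscopic averages of the field, and this property is stable under small shifts. Flipping a cluster of negligible mass would change its sign without changing those averages.

\subsection{The free field}

We use two results on the massless metric graph free field $\Phi_\eps$ in a square, with zero boundary conditions and dyadic mesh.

\begin{theorem}[Aru--Lupu--Sep\'ulveda]\label{thm:ALS}\
\begin{enumerate}[a)]
\item \textup{\cite{ALS23}} Suppose that $\Phi_\eps$ converges almost surely in $H^{-2}$ to the continuum free field $\Phi$. There is a sequence of pairwise disjoint compact sets with signs, measurable with respect to $\Phi$ and with diameters decreasing to zero, such that the following holds. For each $i$, the cluster of $\Phi_\eps$ with the $i$-th largest diameter converges in probability to the $i$-th set in the Hausdorff metric, together with its sign.
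\item \textup{\cite{ALS20}} For $b>0$, the field can be coupled with a Poisson process of boundary-to-boundary excursions, of intensity proportional to $b^2$ times the excursion measure, whose traces lie in $\{\Phi_\eps+b>0\}$.
\end{enumerate}
\end{theorem}

From now on $\Phi_\eps$ lives on $Q_4$. The excursions that contain a circuit in $Q_2$ around $Q_1$ have measure bounded from below as $\eps\to0$. By b) and symmetry,
\begin{equation}\label{eq:high}
\PP\big(\{\Phi_\eps\geqslant b\}\text{ or }\{\Phi_\eps\leqslant-b\}\text{ connects $Q_1$ to $\partial Q_2$}\big)\leqslant2e^{-cb^2}.
\end{equation}

A \emph{rule} consists of a finite cover of $Q_1$ by closed squares $I_j\subset Q_1$, a vector $g=(g_1,\dots,g_k)$ of smooth functions supported in the interior of $Q_3$, and sets $A_j^\pm\subset\R^k$ with $\dist(A_j^+,A_j^-)>0$. A field $w$ \emph{obeys} the rule if, for all $j$ and both signs,
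\[
\{\pm w>0\}\text{ connects $I_j$ to $\partial Q_2$}\quad\Longrightarrow\quad w(g)\in A_j^\pm .
\]

\begin{lemma}\label{lem:rule}
For all $\kappa>0$ and $K<\infty$ there are a rule and $\eta>0$ with the following property. Let $\eps$ be small, let $\Phi_\eps'$ be the zero boundary field on $Q_4$ with a mass in $[0,m]$, and let $f$ have Lipschitz constant at most $K$ on $Q_{7/2}$. Then, with probability at least $1-\kappa$, all fields $\Phi_\eps'+f+Z$ with $\|Z\|_\infty\leqslant\eta$ obey the rule.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We first treat the massless field with $f=0$. Couple the fields so that $\Phi_\eps\to\Phi$. In $Q_3$, write $\Phi_\eps$ as a zero boundary field $\Phi_\eps^\circ$ plus an independent harmonic function $h_\eps$. Take a smooth $\vartheta$ equal to one on $Q_2$ and supported in the interior of $Q_3$. The field $\Psi_\eps:=\Phi_\eps^\circ+\vartheta h_\eps$ agrees with $\Phi_\eps$ on $Q_2$. Its limit $\Psi$ is measurable with respect to the restriction of $\Phi$ to the interior of $Q_3$.

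Let $\eta_\eps\to0$. Given $h_\eps$, the fields $\Psi_\eps\pm\eta_\eps\vartheta$ are Cameron--Martin shifts of $\Phi^\circ_\eps$. Their densities converge jointly with the field and are uniformly integrable. Theorem~\ref{thm:ALS}\,a) therefore applies to them, and their signed clusters converge in probability to those of $\Psi$.

Let $\mathcal K^\pm$ be the union of the clusters of $\Psi$ with sign $\pm$ and diameter at least one. These are disjoint compact sets. Let $E_j^\pm$ be the event that $I_j$ meets $\mathcal K^\pm$. We have shown that
\begin{equation}\label{eq:upper}
\PP\big(\{\pm\Phi_\eps>-\eta_\eps\}\text{ connects $I_j$ to $\partial Q_2$, and $E_j^\pm$ fails}\big)\to0 .
\end{equation}
Choose the cover so fine that $\bigcup_j(E_j^+\cap E_j^-)$ has probability at most $\kappa/4$. Regard the $E_j^\pm$ as sets of distributions on the interior of $Q_3$. By inner regularity, choose compact sets $C_j^\pm\subset E_j^\pm\setminus E_j^\mp$ whose complements in these sets have total probability at most $\kappa/4$.

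Disjoint compact sets of distributions are separated by finitely many test functions. So there are $g$ and $\eta_0>0$ such that the images of $C_j^+$ and $C_j^-$ under $w\mapsto w(g)$ are at distance at least $3\eta_0$, for all $j$. Let $A_j^\pm$ be the $\eta_0$-neighbourhoods of these images. Since \eqref{eq:upper} holds for every sequence $\eta_\eps\to0$ and $\Phi_\eps(g)\to\Phi(g)$, this rule has the required property for some $\eta>0$.

\textbf{Step 2.} The law of $\Phi_\eps'$ has a density with respect to that of $\Phi_\eps$ which is bounded in every $L^p$, $p<\infty$. It is proportional to the exponential of a Wick-ordered mass term. If $|f(0)|\leqslant b'$, then the law of $\Phi_\eps'+f$ on $Q_3$ also has a density bounded in $L^2$, by a constant depending on $K$ and $b'$. So Step~1, with a smaller $\kappa$, gives a rule that works for $|f(0)|\leqslant b'$, for any given $b'$.

To handle large $f(0)$, add a test function $g_0\geqslant0$ of integral one. By \eqref{eq:high} and a Gaussian tail bound, there is $b=b(\kappa,K)$ such that, with probability at least $1-\kappa/2$, every $w=\Phi_\eps'+f+Z$ with $\|Z\|_\infty\leqslant1$ satisfies
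\[
|w(g_0)-f(0)|\leqslant b,\qquad\{\pm w>0\}\text{ connects $Q_1$ to $\partial Q_2$}\ \Longrightarrow\ \pm f(0)\geqslant-b .
\]
Take the rule for $b'=3b+1$ and error probability $\kappa/2$. Replace $A_j^\pm$ by
\[
\big(A_j^\pm\cap\{\pm w(g_0)\geqslant-2b\}\big)\cup\{\pm w(g_0)\geqslant2b+1\}.
\]
The new sets are still at positive distance, and the new rule is obeyed when $|f(0)|\leqslant b'$. If $f(0)>b'$, there is no negative connection and $w(g_0)\geqslant2b+1$, so it is obeyed again. The case $f(0)<-b'$ is symmetric.
\end{proof}

Given a rule, call a block \emph{bad} if the field in it, rescaled to $Q_4$, or one of its reflections does not obey the rule.

\begin{lemma}\label{lem:bad}
For every $\kappa>0$ there are a rule and $R\leqslant1$ such that $\zeta(\mathrm{bad})\leqslant\kappa$ for all small $\eps$ and all $\T$.
\end{lemma}

\begin{proof}
Consider the free field on a torus $\T_0$, in units where the blocks are translates of $Q_4$. Its mass is $mR\leqslant m$. Given the values on the boundaries of the blocks, it is the sum of independent zero boundary fields and the massive harmonic extension $f$ of these values.

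Let $X_B$ be the Lipschitz constant of $f$ on the copy of $Q_{7/2}$ in the block $B$. By the mean value inequality, $X_B^2$ is bounded by a constant times the integral of $|\nabla f|^2$ over the copy of $Q_{15/4}$. The Gaussian vector $\nabla f$, restricted to these inner squares, has covariance at most the identity, because $f$ is a conditional expectation of the free field. By the interior estimates for the Poisson kernel, its covariance has trace $O(1)$ per block. So for any set $S$ of blocks,
\[
\PP(X_B>K\text{ for all }B\in S)\leqslant(Ce^{-cK^2})^{|S|}.
\]
On the blocks with $X_B\leqslant K$ we apply Lemma~\ref{lem:rule} conditionally on $f$, with error probability $\kappa'$. Summing over $S$ gives
\[
\zeta^0_{\T_0}(\mathrm{bad}^\eta)\leqslant Ce^{-cK^2}+4\kappa'.
\]
The rule and $\eta$ do not depend on $R$ or $\T_0$, and $\eta$ may be decreased. Choose $K$ large and then $\kappa'$ and $\eta$ small. Now choose $R$ and $\T_0$ according to Proposition~\ref{prop:compare}.
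\end{proof}

\subsection{The interacting field}

For $z\in\Z^2$, the \emph{cell} $z$ is the square $2Rz+Q_R$, and its block is $2Rz+Q_{4R}$. A cluster is \emph{light} at $z$ if it connects the cell to $2Rz+\partial Q_{2R}$ and has mass less than $c_0$ in the block.

\begin{proposition}\label{prop:mass}
For every $\kappa>0$ there are $R\leqslant1$ and $c_0>0$ such that, for all small $\eps$, all $\T$ and every set $S$ of cells,
\[
\PP(\text{some cluster is light at all }z\in S)\leqslant\kappa^{|S|}.
\]
\end{proposition}

\begin{proof}
Take the rule and $R$ from Lemma~\ref{lem:bad}, with $\zeta:=\zeta(\mathrm{bad})$ small. Choose $c_0$ so small that flipping a cluster of mass less than $c_0$ in a block moves the rescaled vector $v(g)$ by less than $\min_j\dist(A_j^+,A_j^-)$.

Choose $S'\subset S$ in one residue class modulo $4$, with $|S'|\geqslant|S|/16$. The blocks of $S'$ belong to a single tiling. On the event in question, select a cluster $\cC$ that is light on $S$, by a rule depending only on $|v|$. Let $v'$ be obtained by flipping $\cC$, and put $v'=v$ off the event. Then $v'$ has the same law as $v$.

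For $z\in S'$, the cluster $\cC$ connects some rescaled square $I_j$ to $\partial Q_2$. It is positive in one of $v,v'$ and negative in the other. If both fields obeyed the rule in this block, then one of $v(g),v'(g)$ would lie in $A_j^+$ and the other in $A_j^-$. This contradicts the choice of $c_0$.

So at least half of the blocks of $S'$ are bad for $v$, or at least half are bad for $v'$. By \eqref{eq:chess}, the probability of this is at most $2\cdot2^{|S'|}\zeta^{|S'|/2}\leqslant(4\zeta^{1/2})^{|S|/16}$, which is at most $\kappa^{|S|}$ for small $\zeta$.
\end{proof}

\section{Decay of correlations}

A \emph{path} of length $n$ is a sequence of distinct cells $z_0,\dots,z_n$ in which consecutive cells share at least a corner. We lift it to $\Z^2$. The next lemma is deterministic.

\begin{lemma}\label{lem:tubes}
Let $M\geqslant2$ be an integer, let $J=8M^2$, and let $n$ be a multiple of $M^J$. For every path of length $n$ there is $L\in\{M,M^2,\dots,M^J\}$ such that at least $3n/4$ of the points $z_0,\dots,z_{n-1}$ lie within distance $3L/M$ of the polygon with vertices $z_0,z_L,z_{2L},\dots,z_n$.
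\end{lemma}

\begin{proof}
Let $w_i=z_{i+1}-z_i$, and let $w^{(j)}$ be obtained by averaging $w$ over consecutive intervals of length $M^j$. In the normalised $\ell^2$ norm, the differences $w^{(j-1)}-w^{(j)}$ are orthogonal and $\|w\|^2\leqslant2$. So $\|w^{(j-1)}-w^{(j)}\|^2\leqslant1/(4M^2)$ for some $1\leqslant j\leqslant J$. Put $L=M^j$.

By Markov's inequality, on at least three quarters of the intervals of length $L$ the mean of $|w^{(j-1)}-w^{(j)}|^2$ is at most $M^{-2}$. On such an interval, the points $z_i$ with $i$ a multiple of $L/M$ lie within $L/M$ of the chord, by the Cauchy--Schwarz inequality. Every other point is within $\sqrt2L/M$ of one of these.
\end{proof}

\begin{proposition}\label{prop:decay}
Let $\chi(h)<\infty$. There are $C,\gamma>0$ and a neighbourhood $I$ of $h$ with the following property. For all large $\T$, all $\eps=\eps_k$ with $k\geqslant k(\T)$, all external fields in $I$, every cell $z_0$ and all $D\geqslant0$,
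\[
\PP(\text{a cluster of diameter at least $D$ meets }z_0)\leqslant Ce^{-\gamma D}.
\]
\end{proposition}

\begin{proof}
Take $R$ and $c_0$ from Proposition~\ref{prop:mass}, with $\kappa=(16e)^{-4}$. Put $\chi=1\vee\chi(h)$. The integer $M$ is chosen below, and $J=8M^2$. A cluster $\cC$ of diameter at least $D$ that meets $z_0$ also meets all cells of a path from $z_0$ of length $n\geqslant cD$. For large $D$ we may take $n$ to be a multiple of $M^J$. The cluster connects each of these cells to the boundary of the doubled cell.

\textbf{Step 1: light cells.} There are at most $8^n$ paths, and at most $2^n$ subsets of $\{z_0,\dots,z_{n-1}\}$ for each. By Proposition~\ref{prop:mass}, the probability that a cluster is light at $n/4$ or more of the cells of some path is at most $(16\kappa^{1/4})^n=e^{-n}$. We discard this event.

\textbf{Step 2: covering by tubes.} Take $L$ from Lemma~\ref{lem:tubes}. Round the vertices of the polygon to the grid $z_0+(L/M)\Z^2$. For each $L$ there are at most $(2M+5)^{2n/L}$ rounded polygons. Let $\Lambda$ be the union of the cells whose index is within distance $10L/M$ of the rounded polygon. Then
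\[
|\Lambda|\leqslant C_1nL/M,
\]
where $C_1\geqslant c_0$ is independent of $M$, $L$ and $n$.

At least $n/2$ cells of the path are within $3L/M$ of the polygon and are not light. Their blocks lie in the interior of $\Lambda$, and each vertex belongs to at most $25$ blocks. Therefore
\[
\cC(1_\Lambda)\geqslant c_0n/50 .
\]

\textbf{Step 3: the cost of a tube.} Let $c_1:=c_0/(100C_1\chi)$ and $t:=c_1M/L\leqslant1$. As $L$ varies, $t$ takes only $J$ values. By the definition of $\chi(h)$ and Corollary~\ref{cor:limits}, for these values
\[
p_{\eps,\T}(h'+t/\sqrt2)+p_{\eps,\T}(h'-t/\sqrt2)-2p_{\eps,\T}(h')\leqslant\chi t^2 ,
\]
provided that $h'$ lies in a small neighbourhood $I$ of $h$, $\T$ is large and $k\geqslant k(\T)$. Applying \eqref{eq:field} to both copies gives $\E e^{tv(1_\Lambda)}\leqslant e^{\chi t^2|\Lambda|}$. By Lemma~\ref{lem:swap}\,b), for each fixed $\Lambda$,
\[
\PP\big(\exists\,\cC:\cC(1_\Lambda)\geqslant c_0n/50\big)\leqslant4\exp\Big(-\frac{tc_0n}{50}+\frac{C_1\chi t^2nL}M\Big)=4\exp\Big(-\frac{c_0c_1M}{100}\,\frac nL\Big).
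\]
Choose $M$ so that $c_0c_1M/100\geqslant2\log(2M+5)+1$. Summing over the rounded polygons and over $L$, the probability in the statement is at most
\[
e^{-n}+4J\exp(-n/M^J).\qedhere
\]
\end{proof}

One can take $M=O(\chi\log(2\chi))$. This gives the bound on $\gamma$ stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A convex function on $\R$ is twice differentiable almost everywhere, so $\R\setminus\mathcal G$ has measure zero. Let $h\in\mathcal G$, and take $I$ from Proposition~\ref{prop:decay}.

For cells $z,z'$, the sign symmetry and H\"older's inequality give
\[
\Cov_\nu(\varphi(1_z),\varphi(1_{z'}))=\E\big[v(1_z)v(1_{z'});\text{ a cluster meets $z$ and $z'$}\big]\lesssim e^{-c\dist(z,z')}.
\]
Here the fourth moments are bounded by \eqref{eq:field}. Summing over $z$ and $z'$ shows that $p_{\eps,\T}''\leqslant C$ on $I$. Thus $p'$ is Lipschitz on $I$, and $I\subset\mathcal G$. So $\mathcal G$ is open.

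Let $F$ be a bounded continuous function of finitely many averages of $\varphi$ against compactly supported test functions. By Lemma~\ref{lem:swap}\,c) and Proposition~\ref{prop:decay}, doubling a side of a large torus with shorter side $L$ changes $\nu_{\T,h}(F)$ by at most $C\|F\|_\infty L^2e^{-\gamma L/4}$. These errors are summable. With the tightness from Corollary~\ref{cor:limits}, this proves convergence to a measure $\nu_h$. Reflection positivity passes to the limit. So does invariance under dyadic translations, which extends to all translations by continuity. This proves a).

For such cylinder functions, b) follows from Lemma~\ref{lem:swap}\,a) and Proposition~\ref{prop:decay}, after summing over the cells that meet $A$. It extends to bounded measurable observables by approximation.

Finally, let $H$ be the Osterwalder--Schrader Hamiltonian and $\Omega$ the vector associated with the constant $1$. Let $\hat F$ be the vector associated with a bounded local observable $F$ at positive times. By b),
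\[
\langle\hat F,e^{-tH}\hat F\rangle-|\langle\Omega,\hat F\rangle|^2\leqslant C_Fe^{-\gamma t},\qquad t\geqslant0 .
\]
So the spectral measure of the component of $\hat F$ orthogonal to $\Omega$ is supported in $[\gamma,\infty)$. These vectors are dense, which proves c).
\end{proof}

\appendix
\section{The scale decomposition}\label{app}

We recall the construction of \cite{Bau}. Let $f\geqslant0$ be an even Schwartz function with $\hat f$ supported in $[-1,1]$ and $\int_0^\infty tf(t)\,\dd t=1$. Put $a=\eps/2$ and $A=m^2-\Delta_\eps$. For small $\eps$, the equation $a^2A=4\sin^2(\Theta/2)$ defines an operator $\Theta$ with spectrum in $(0,\pi)$. Set
\[
\Gamma_s:=s\sum_{n\in\Z}f\Big(\frac{s(\Theta-2\pi n)}a\Big)=\frac a{2\pi}\sum_{|k|\leqslant s/a}\hat f(ka/s)\cos(k\Theta),
\]
where the equality is Poisson summation.

The first expression shows that $\Gamma_s\geqslant0$ and that
\[
\int_0^\infty\Gamma_s\,\dd s=\sum_n\frac{a^2}{(\Theta-2\pi n)^2}=A^{-1}.
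\]
The second shows that $\Gamma_s$ is a polynomial in $A$ of degree at most $s/a$. Its range is therefore at most $2s$.

The symbol of $\Gamma_s$ is $O(\eps)$ for $s\leqslant\eps$. For $s\geqslant\eps$ it is $O(s(1+s|p|+sm)^{-k})$ for every $k$. Fourier inversion gives the derivative bounds in \eqref{eq:kernel}. On a torus with sides at least $s$, the sum over the non-zero momenta gives in the same way $\Var(\nabla^jW_s(x))\lesssim\ell_s^{-2j}$ for $j\geqslant1$.

Finally, the symbol of $\Theta/a$ is $(|p|^2+m^2)^{1/2}(1+O(\eps^2(|p|^2+m^2)))$. For $\eps\leqslant s\leqslant1$ this yields
\[
\Gamma_s(0)=\frac1{2\pi s}\big(1+O(\eps/s)+O(s)\big),
\]
and integration in $s$ gives the second estimate in \eqref{eq:kernel}.

\end{document}
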